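\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,theorem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\def\pf{\bigskip\noindent {\bf Proof.}~~}
\def\proofsquare{\hfill $\blacksquare$\bigskip}

\newcounter{SectionStep}[section]
\newcommand{\step}[1]{(\refstepcounter{SectionStep}\arabic{SectionStep}) \emph{#1}}
\newcommand{\stepref}[1]{(\ref{#1})}
\newcommand{\cost}{\operatorname{cost}}

\begin{document}
\title{Odd $K_t$ minors and colorings below the bound $2t-6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that every graph on $n \ge t$ vertices with no odd $K_t$ minor has chromatic number at most $2t - t^2/n + O(n^{49/50})$.
When $n = O(t)$, this takes the chromatic number below the factor two that Reed and Seymour obtained for fractional colorings.
For large $t$ and $n \le t^{1.01}$, it gives fewer than the $2t-6$ colors sought by Rolek and Song.
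We also prove two results with no restriction on the order.
Graphs with no $K_8$ minor are $9$-colorable and graphs with no $K_9$ minor are $11$-colorable, and every $t$-chromatic graph has a half-integral odd $K_t$ minor.
\end{abstract}

\section{Introduction}\label{sec:Intro}

Graphs in this paper are finite and have no loops or parallel edges.
We write $|G|$, $\delta(G)$, $\alpha(G)$, and $\chi(G)$ for the order, minimum degree, independence number, and chromatic number of $G$.
For $S \subseteq V(G)$, the set $N(S)$ consists of the vertices outside $S$ that have a neighbor in $S$.
For disjoint sets $S$ and $T$, the number of edges between them is $e(S,T)$, and they are \emph{adjacent} if $e(S,T) > 0$.
A graph has an \emph{odd $K_t$ minor} if it contains $t$ disjoint trees whose vertices can be colored red and blue so that every tree is properly colored and every two trees are joined by a monochromatic edge.
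A graph with no $K_t$ minor has no odd $K_t$ minor, but the converse fails even for bipartite graphs.

Hadwiger~\cite{Hadwiger} conjectured that $t-1$ colors suffice for graphs with no $K_t$ minor.
This holds for $t \le 6$ (see~\cite{RST}).
For the next values of $t$, the known bounds rest on extremal functions.
We will need the following weak form of two of them.

\begin{thm}\label{thm:Extremal}
(J\o rgensen~\cite{Jorgensen}, Song and Thomas~\cite{SongThomas})
For $t \in \{8,9\}$, a nonempty graph $G$ with no $K_t$ minor has fewer than $(t-2)|G|$ edges.
\end{thm}

Albar and Gon\c calves~\cite{AG} proved that $2t-6$ colors suffice when $t \in \{7,8\}$.
Rolek and Song~\cite{RolekSong} added the case $t = 9$, and showed that the same bound would follow for all larger $t$ from a conjecture on the extremal function.
In the same program, Rolek~\cite{RolekExtremal} found the extremal function for $K_9$ with two edges removed, and used it in~\cite{RolekColor} to color the graphs with no such minor with ten colors.

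For large $t$, the natural benchmark is $2t$.
Duchet and Meyniel~\cite{DM} showed that a graph $G$ with no $K_t$ minor has $|G| \le (2\alpha(G)-1)(t-1)$, and Reed and Seymour~\cite{RS} showed that its fractional chromatic number is at most $2(t-1)$.
Fox~\cite{Fox} and Balogh and Kostochka~\cite{BK} improved the factor two for the ratio $|G|/\alpha(G)$, but their results do not give colorings.
Delcourt and Postle~\cite{DP} reduced the existence of a linear bound on $\chi(G)$ to graphs of order $t(\log t)^{O(1)}$.
Norin and Steiner~\cite{NS} then proved a linear bound, starting from the following theorem.

\begin{thm}\label{thm:NS}
(Norin and Steiner~\cite{NS})
Let $0 < \varepsilon < 1/2$ and let $t$ be sufficiently large.
If $G$ has no $K_t$ minor and $|G| \le t(\log t)^{1/2-\varepsilon}$, then $\chi(G) \le (4+\varepsilon)t$.
\end{thm}

For graphs of arbitrary order, Postle and Wood~\cite{PW} obtained the bound $200t$, later lowered to $30t$.
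Hadwiger's conjecture itself was disproved by OpenAI~\cite{OpenAI}, and a refinement by Ryan (see~\cite{PW}) shows that $(3/2-o(1))t$ colors can be necessary.
For graphs with no odd $K_t$ minor, this lower bound had been proved earlier by K\"uhn, Sauermann, Steiner, and Wigderson~\cite{KSSW}.
All of these examples have independence number two, and hence $O(t)$ vertices.
Kawarabayashi and Reed~\cite{KR} extended the fractional bound $2t$ to odd minors.
Upper bounds on the chromatic number transfer to odd minors by an argument of Steiner~\cite{Steiner}, which doubles the number of colors.

Our main result replaces the coefficient $4$ in Theorem~\ref{thm:NS} by $2$, gains a further term, covers a polynomially larger range, and applies to odd minors with no loss.

\begin{thm}\label{thm:Main}
There is a constant $c$ such that, for all integers $n \ge t \ge 1$, every graph $G$ on $n$ vertices with no odd $K_t$ minor satisfies
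\[
\chi(G) \le 2t - \frac{t^2}{n} + c\,n^{49/50}.
\]
\end{thm}

If $t \le n \le t^{1.01}$, then $t^2/n \ge t^{0.99}$ and $n^{49/50} \le t^{0.9898}$.
If instead $\alpha(G) \le a$ for a fixed $a$, then $n \le a\chi(G)$, so the theorem gives $n = O(t)$ and $\chi(G) \le 2t - t^2/(a\chi(G)) + o(t)$.
We therefore have the following.

\begin{cor}\label{cor:Main}
Let $G$ be a graph with no odd $K_t$ minor.
If $t$ is sufficiently large and $|G| \le t^{1.01}$, then $\chi(G) \le 2t - \frac12 t^{0.99}$.
If $\alpha(G) \le a$ for a fixed integer $a \ge 2$, then $\chi(G) \le (1 + \sqrt{1-1/a} + o(1))t$.
\end{cor}

We also go below $2t-6$ in the two largest cases treated in~\cite{RolekSong}, for graphs of any order.

\begin{thm}\label{thm:Small}
For $t \in \{8,9\}$, every graph with no $K_t$ minor is $(2t-7)$-colorable.
\end{thm}

Our last result says that Hadwiger's conjecture and its odd version both become true, for every $t$, when each vertex may be used twice.

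\begin{thm}\label{thm:Half}
If $\chi(G) \ge t$, then $G$ contains $t$ trees with bipartitions $(X_i, Y_i)$ such that $X_1, \dots, X_t$ are nonempty, pairwise disjoint, and pairwise adjacent, and $Y_1, \dots, Y_t$ are pairwise disjoint.
Consequently, replacing each vertex of $G$ by two nonadjacent twins gives a graph with an odd $K_t$ minor.
\end{thm}

The proof of Theorem~\ref{thm:Main} can be viewed as rounding Theorem~\ref{thm:Half}.
We build pairwise adjacent color classes, keep a little more than half of them, and connect each class that we keep through vertices of the others.
The parity arguments come from Reed and Seymour~\cite{RS}.
The new point is that a connecting vertex is not chosen while the classes grow.
Instead we record many candidates for it, control the demand on the candidates by exponential weights (see~\cite{FS}), and make all the choices at the end by Hall's theorem.

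These results do not give the bound $2t-6$ for all graphs with no $K_t$ minor, since the error term in Theorem~\ref{thm:Main} dominates when $n$ is large.
Nor do they reach the coefficient $3/2$ suggested by the lower bounds.

Section~\ref{sec:Prelim} contains the lemmas.
Theorems~\ref{thm:Main}, \ref{thm:Small}, and~\ref{thm:Half} are proved in Sections~\ref{sec:Main}, \ref{sec:Small}, and~\ref{sec:Half}, respectively.

\section{Preliminaries}\label{sec:Prelim}

We start with the two lemmas needed for Theorem~\ref{thm:Main}.
In both, $n$ is sufficiently large,
\[
L := n^{1/50}, \qquad D := \lceil L^{10} \rceil,
\]
$G$ is a graph with $|G| \le n$ and $\alpha(G) \le L$, and $w$ is a nonnegative weight function on $V(G)$.
We write $w(S)$ for the total weight of a set $S$.

A \emph{link} consists of two distinct vertices $x,y$, its \emph{ends}, and a set $S$ of $D$ common neighbors of $x$ and $y$.
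Its \emph{cost} is $w(S)/D$, and $\cost_w(\Lambda)$ is the total cost of a set $\Lambda$ of links.
We regard a link as an edge between its ends, so that we may speak of a tree of links.
A triple $(x,u,y)$ of distinct vertices with $ux, uy \in E(G)$ is \emph{bad} if no link with ends $x,y$ has cost at most $w(u)$.
For given $x$ and $y$, fewer than $D$ vertices $u$ give a bad triple, since $D$ such vertices would form a link of cost at most the largest of their weights.

A \emph{sparse cut} of $C \subseteq V(G)$ is a set $S \subseteq C$ with $1 \le |S| \le |C|/2$ and $e(S, C \setminus S) < L^{47}|S|$.

\begin{lem}\label{lem:Path}
Let $C \subseteq V(G)$ have no sparse cut, and let $A, B \subseteq C$ with $|A| \ge L^{44}$ and $|B| \ge L^{47}$.
Let $F \subseteq V(G)$ with $|F| \le 2L$.
Then $G[C]$ has a path $Q$ from $A$ to $B$ such that no bad triple $(x,u,y)$ has $u \in V(Q)$ and $x, y \in V(Q) \cup F$.
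\end{lem}

\pf
Put $\gamma := L^{44}/2$ and $S_0 := B$.
Obtain $S_{j+1}$ from $S_j$ by adding every vertex of $C$ with at least $\gamma$ neighbors in $S_j$.
Since $|S_j| \ge L^{47}$ and $|C| \le L^{50}$,
\[
e(S_j, C \setminus S_j) \ge L^{47} \min\{|S_j|, |C \setminus S_j|\} \ge 2\gamma |C \setminus S_j|.
\]
The vertices outside $S_{j+1}$ account for at most $\gamma|C \setminus S_j|$ of these edges.
Thus $|S_{j+1} \setminus S_j| \ge \gamma |C \setminus S_j|/n$, and so $|C \setminus S_j| \le n(1 - L^{-6}/2)^j$.
It follows that $S_j = C$ for $j = \lfloor L^7 \rfloor - 1$.

Start $Q$ at a uniformly random vertex of $A$.
While its last vertex lies in $S_j \setminus S_{j-1}$ for some $j \ge 1$, extend it to a uniformly random neighbor in $S_{j-1}$.
The path ends in $B$ and has at most $L^7$ vertices, each chosen from at least $\gamma$ options.
Hence any $r$ given distinct vertices all lie on $Q$ with probability at most $\theta^r$, where $\theta := L^7/\gamma = 2L^{-37}$.
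The expected number of bad triples of the stated kind is therefore at most
\[
D\theta\,(|F| + n\theta)^2 \le 2L^{10} \cdot 2L^{-37} \cdot 9L^{26} = 36/L < 1.
\]
So some outcome has none.
\proofsquare

The next lemma either starts a new color class or enlarges an old one.
In both cases the newly colored vertices pay for the new links, and in the first case there is a surplus.

\begin{lem}\label{lem:Step}
Let $C \subseteq V(G)$ be nonempty with no sparse cut.
Let $\mathcal{A}$ be a family of independent sets, each disjoint from $C$ and with at least $|C|/L^3$ neighbors in $C$.
Then there are a nonempty independent set $X \subseteq C$ and a set $\Lambda$ of links satisfying one of the following.
\begin{itemize}
\item[(a)] $X$ is adjacent to every member of $\mathcal{A}$, the links of $\Lambda$ form a tree on $X$, and $\cost_w(\Lambda) \le w(X) - w(C)/|C|$.
\item[(b)] For some $I \in \mathcal{A}$, the set $I \cup X$ is independent, the links of $\Lambda$ form a tree on $X$ together with one vertex of $I$, and $\cost_w(\Lambda) \le w(X)$.
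\end{itemize}
\end{lem}

\pf
Choose a nonempty independent set $X_0 \subseteq C$ and a tree of links $\Lambda_0$ on $X_0$ so that $\sigma := w(X_0) - \cost_w(\Lambda_0)$ is maximum.
Single vertices are allowed, so $\sigma \ge w(C)/|C|$.
Thus (a) holds unless some $I \in \mathcal{A}$ is not adjacent to $X_0$.
Fix such an $I$.
It has a neighbor in $C \setminus X_0$, so $|C| \ge 2$.
Since no single vertex is a sparse cut, $\delta(G[C]) \ge L^{47}$.
We may therefore apply Lemma~\ref{lem:Path} with $A = N(I) \cap C$, $B = N(X_0) \cap C$, and $F = I \cup X_0$ to get a path $Q$.

Let $v_1 \dots v_r$ be a shortest path from $A$ to $B$ in $G[V(Q)]$.
It is induced, only $v_1$ has a neighbor in $I$, and only $v_r$ has a neighbor in $X_0$.
It avoids $X_0$, because $v_1 \notin X_0$ and a vertex of $X_0$ would be preceded by a vertex of $B$.
Choose a neighbor $v_0 \in I$ of $v_1$ and a neighbor $v_{r+1} \in X_0$ of $v_r$.
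For $1 \le i \le r$ the triple $(v_{i-1}, v_i, v_{i+1})$ is not bad, so some link $\lambda_i$ with ends $v_{i-1}, v_{i+1}$ has cost at most $w(v_i)$.
Let $V_1$ and $V_2$ consist of the vertices among $v_1, \dots, v_r$ of odd and of even index, respectively.

Assume first that $r$ is odd.
The links $\lambda_2, \lambda_4, \dots, \lambda_{r-1}$ form a tree on $V_1$, so $w(V_1) - w(V_2) \le \sigma$.
Put $X := X_0 \cup V_2$ and $\Lambda := \Lambda_0 \cup \{\lambda_1, \lambda_3, \dots, \lambda_r\}$.
Then $I \cup X$ is independent and $\cost_w(\Lambda) \le w(X_0) - \sigma + w(V_1) \le w(X)$, so (b) holds.

Now assume that $r$ is even.
Then $X_0 \cup V_1$ is independent, and $\Lambda_0 \cup \{\lambda_2, \lambda_4, \dots, \lambda_r\}$ is a tree on it.
The maximality of $\sigma$ gives $w(V_1) \le w(V_2)$.
Hence (b) holds with $X := V_2$ and $\Lambda := \{\lambda_1, \lambda_3, \dots, \lambda_{r-1}\}$.
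\proofsquare

The next three lemmas are for Theorem~\ref{thm:Small}.
The first turns Kempe chains into a rooted complete bipartite minor, a type of problem studied by K\"undgen, Pelsmajer, and Ramamurthi~\cite{KPR}.
We do not claim it as new.
An unrooted form appears in Biswal, Lee, and Rao~\cite{BLR}, and we recall the matroid argument from work of Erginsoy.
We include a proof.
It uses the theorem of Rado~\cite{Rado} that a finite family of subsets of a matroid has an independent transversal if every $j$ of the sets have a union of rank at least $j$.

\begin{lem}\label{lem:Kempe}
Let $G$ be properly colored, and let $A$ and $B$ be disjoint sets of vertices such that no two vertices of $A \cup B$ have the same color.
Suppose that all $a \in A$ and $b \in B$ are joined by a path using only their two colors.
Then there are disjoint connected sets $W_r \ni r$ for $r \in A \cup B$, using only colors of $A \cup B$, such that $W_a$ is adjacent to $W_b$ for all $a \in A$ and $b \in B$.
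\end{lem}

\pf
We use induction on $|G|$, and may assume that only the colors of $A \cup B$ occur.
Let $V_A$ and $V_B$ be the sets of vertices outside $A \cup B$ with a color of $A$ and of $B$, respectively.
If both are empty, then $A$ is complete to $B$ and we are done.
So by symmetry assume that $V_B \ne \emptyset$ and $|V_B| \ge |V_A|$.

For $x \in V_B$, let $E_x$ be the set of pairs of distinct neighbors of $x$ in $A \cup V_A$ that have equal colors.
For $X \subseteq V_B$, let $\rho(X)$ be the rank of $\bigcup_{x \in X} E_x$ in the cycle matroid of the complete graph on $A \cup V_A$.
Each pair lies within one of $|A|$ color classes, so $\rho(V_B) \le |V_A| \le |V_B|$.
Choose a minimal nonempty $X \subseteq V_B$ with $\rho(X) \le |X|$, and choose $X' \subseteq X$ with $|X'| = \rho(X)$.
Every $Y \subseteq X'$ has $\rho(Y) \ge |Y|$.
By Rado's theorem there are distinct pairs $e_x \in E_x$, for $x \in X'$, that form a forest.
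This forest has $\rho(X)$ edges, so every pair in $\bigcup_{x \in X} E_x$ lies within one of its components.

Obtain $G'$ from $G - X$ by identifying the vertices of each component of the forest.
Each component is monochromatic, so $G'$ is properly colored and the vertices of $A \cup B$ remain distinct.
Each component becomes connected in $G$ when we add the vertices $x$ whose pairs $e_x$ it contains, so $G'$ is a minor of $G$.
If one of the given paths passes through $x \in X$, then the two neighbors of $x$ on the path are identified in $G'$.
Thus $G'$ satisfies the hypothesis, and the result follows by induction.
\proofsquare

Let $H$ be a graph with a set $R$ of \emph{roots}.
A \emph{piece} is a connected set of vertices that contains exactly one root.
An \emph{$s$-bunch} is a family of $s \ge 0$ pairwise disjoint, pairwise adjacent pieces.
We call $(H,R)$ \emph{$s$-good} if it has two vertex-disjoint bunches with $s$ pieces in total.

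\begin{lem}\label{lem:Alpha2}
Suppose $\alpha(H) = 2$.
If $|R| = 6$ and $H - R$ has a pair of nonadjacent vertices, then $(H,R)$ is $6$-good.
If $|R| = 7$ and $H - R$ has two disjoint such pairs, then $(H,R)$ is $7$-good.
\end{lem}

\pf
Let $x, y$ be such a pair, and let $E$ be the set of roots adjacent to both.
The other roots form a clique $P_x \subseteq N(x)$ and a clique $P_y \subseteq N(y)$.
For $e \in E$, the piece $\{x,e,y\}$ is adjacent to every vertex outside it.

Let $|R| = 6$.
If $|E| \le 2$, we add to $P_x$ a piece formed by $x$ and one vertex of $E$, and to $P_y$ a piece formed by $y$ and the other, as far as these vertices exist.
So assume $|E| \ge 3$.
If $R \setminus \{e\}$ and $R \setminus \{f\}$ both induce $C_5$ for distinct roots $e, f$, then $e$ and $f$ have the same neighbors in $R \setminus \{e,f\}$, and so no induced $C_5$ in $R$ contains both.
Hence there is $e \in E$ such that $R \setminus \{e\}$ does not induce $C_5$.
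The complement of $H[R \setminus \{e\}]$ is then triangle-free and is not $C_5$, so it is bipartite.
Thus $R \setminus \{e\}$ splits into two cliques, and we add $\{x,e,y\}$ to either one.

Let $|R| = 7$.
If $E = \emptyset$, we use $P_x$ and $P_y$.
Otherwise choose $e \in E$, apply the first statement to $H - \{x,e,y\}$, and add $\{x,e,y\}$ to either bunch.
\proofsquare

\begin{lem}\label{lem:Alpha3}
If $\alpha(H) = 3$, $|R| = 8$, and $H - R$ has an independent set $\{x,y,z\}$, then $(H,R)$ is $6$-good.
\end{lem}

\pf
Suppose not.
Then there are no two disjoint $3$-bunches.
There is also no $4$-bunch, since the four roots it misses would contain an edge.
For $u \in \{x,y,z\}$, put $R_u := R \cap N(u)$.
An edge in $R_u$ and a third vertex $r \in R_u$ give a $3$-bunch, with $\{r,u\}$ as the third piece.
In the same way we see that $R_u$ has no triangle if $|R_u| \ge 4$.

We may assume that $|R_z| \le |R_x|, |R_y|$.
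Put $M := R \setminus R_z$.
Then $M \cup \{x,y\}$ has independence number two, so $|M| \le 5$ by Lemma~\ref{lem:Alpha2}.
We claim that any four roots of $M$ either give a $3$-bunch with the help of $x$ and $y$, or split into an edge in $R_x$ and an edge in $R_y$.
If one of them, say $e$, is adjacent to both $x$ and $y$, we use $\{x,e,y\}$ and an edge among the other three.
Otherwise they split into a clique in $R_x$ and a clique in $R_y$, and the claim follows.

Assume first that $|R_z| = 3$.
Suppose $M$ has an edge in $R_x$ and a disjoint edge in $R_y$.
The fifth vertex of $M$ is adjacent to $x$, say, and this gives one $3$-bunch.
If $R_z$ has an edge, then $z$ gives a second.
Otherwise $y$ has a neighbor in $R_z$, since $\alpha(H) = 3$, and then $y$ gives a second.
So no such edges exist, and by the claim any four roots of $M$ give a $3$-bunch with $x$ and $y$.
Hence $R_z \cup \{z,m\}$ contains no $3$-bunch for any $m \in M$.
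It follows that $R_z$ is independent, and that each $m \in M$ has exactly one neighbor in $R_z$, because two neighbors $a,b$ would give the bunch $\{a,z\}, \{m\}, \{b\}$.
Since $\alpha(H) = 3$, each vertex of $R_z$ forms a clique with its neighbors in $M$.
These three cliques partition $R$ and have at most three vertices each.
So two of them are triangles, a contradiction.

Thus $|R_u| \ge 4$ for each $u \in \{x,y,z\}$.
Let $P_u$ be the set of roots adjacent to neither vertex of $\{x,y,z\} \setminus \{u\}$.
It is a clique in $R_u$, so $|P_u| \le 2$.

Assume next that $|R_z| = 4$.
Then $R_z$ has an edge and gives a $3$-bunch with $z$.
By the claim, $M$ splits into an edge in $R_x$ and an edge in $R_y$.
Choose an edge of $R_z$, taking $P_z$ itself if $|P_z| = 2$, and choose $r \in R_z \setminus P_z$ not on this edge.
Then $R_z \setminus \{r\}$ gives a $3$-bunch with $z$, while $r$ and an edge of $M$ give one with $x$ or $y$, a contradiction.

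Finally, assume that $R_x$, $R_y$, and $R_z$ all have at least five vertices.
The sizes of their pairwise intersections sum to at least $15 - 8 = 7$, so after relabeling there are distinct $c_1, c_2, c_3 \in R_x \cap R_y$.
If every edge of $R_z$ had both ends in $\{c_1,c_2,c_3\}$, then one vertex would meet all of these edges, since $R_z$ has no triangle.
This would leave an independent set of size four.
So we may assume that $R_z$ has an edge avoiding $c_1$ and $c_2$.
With a third vertex of $R_z \setminus \{c_1,c_2\}$, it gives a $3$-bunch using $z$.
Since $|R_x \cup R_y| = 8 - |P_z| \ge 6$, some $r \in (R_x \cup R_y) \setminus \{c_1,c_2\}$ is still unused, say $r \in R_x$.
Then $\{r,x\}, \{c_1,y\}, \{c_2\}$ is a second $3$-bunch, a contradiction.
\proofsquare

The last lemma is for Theorem~\ref{thm:Half}.
It is essentially the parity lemma of Reed and Seymour~\cite{RS}.

\begin{lem}\label{lem:Parity}
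Let $C$ be a connected graph and let $\mathcal{N}$ be a family of nonempty subsets of $V(C)$.
Then $C$ has a nonempty connected induced bipartite subgraph, each of whose sides either meets every member of $\mathcal{N}$ or misses a member that the other side meets.
\end{lem}

\pf
Let $H$ be a minimal nonempty connected induced subgraph that meets every member of $\mathcal{N}$.
If $H$ is bipartite, we are done.
So let $K$ be an induced odd cycle of $H$.
By minimality, each vertex of $H$ that is not a cut-vertex is the only vertex of $H$ in some member of $\mathcal{N}$.

For $u \in V(K)$, define a path $Q_u$ as follows.
If $u$ is not a cut-vertex of $H$, let $Q_u$ consist of $u$ alone.
Otherwise take a component of $H - u$ disjoint from $K$, and let $Q_u$ be a shortest path from $u$ to a vertex of this component farthest from $u$.
In either case the last vertex of $Q_u$ is not a cut-vertex of $H$.
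The paths $Q_u$ are disjoint, and the only edges between them belong to $K$.
Since $K$ is odd, it has an edge $uv$ such that $|Q_u|$ and $|Q_v|$ have the same parity.
Then $Q_u$, $uv$, and $Q_v$ form an induced path whose ends lie on opposite sides of its bipartition.
Each end is the only vertex of the path in some member of $\mathcal{N}$, so this path is as required.
\proofsquare

\section{Proof of Theorem~\ref{thm:Main}}\label{sec:Main}

By taking $c$ large, we may assume that $n$ is sufficiently large.
Let $L$ and $D$ be as in Section~\ref{sec:Prelim}.
While there is an independent set of more than $L$ vertices, we give it a new color and delete it.
This uses at most $n/L$ colors.
From now on $G$ denotes the remaining graph, which we may assume is nonempty.
Thus $|G| \le n$ and $\alpha(G) \le L$.

We partition $V(G)$ into independent sets, called \emph{classes}, each carrying a tree of links.
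Classes are created and enlarged by a recursive procedure.
A \emph{call} of the procedure receives a set $C$ of vertices not yet in any class and a family $\mathcal{A}$ of classes.
The first call is on $(V(G), \emptyset)$.
A call with $C = \emptyset$ does nothing, and any other call acts as follows.
\begin{itemize}
\item If $C$ has a sparse cut $S$, it runs the call on $(S, \mathcal{A})$ to completion, and then runs the call on $(C \setminus S, \mathcal{A})$.
\item Otherwise it performs a \emph{round}.
Let $\mathcal{A}'$ consist of the classes in $\mathcal{A}$ that currently have at least $|C|/L^3$ neighbors in $C$.
The other members of $\mathcal{A}$ are \emph{dropped} at this call.
Apply Lemma~\ref{lem:Step} to $C$ and $\mathcal{A}'$, with a weight function specified in~\stepref{st:Weights}.
In outcome (a), create the class $X$ with links $\Lambda$, and run the call on $(C \setminus X, \mathcal{A}' \cup \{X\})$.
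In outcome (b), add $X$ and $\Lambda$ to the class $I$, and run the call on $(C \setminus X, \mathcal{A}')$.
\end{itemize}
A class keeps its identity when it is enlarged.
There are at most $n$ rounds, and every vertex ends in a class.
The classes in the family of any call are pairwise adjacent.
Let $k$ be the largest size of such a family.
\medskip

\step{\label{st:Color} $\chi(G) \le k + 2n/L$.}

Call a pair of adjacent final classes \emph{regular} if both belong to the family of some call, and \emph{irregular} otherwise.
In passing from a call to its descendants, a family gains only newly created classes.
So each class forms a regular pair with at most $k-1$ older classes.

Let $I,J$ be an irregular pair, joined by an edge $uv$, where $u \in I$ was placed in its class before $v \in J$.
If the call placing $u$ is not an ancestor of the call placing $v$, then $uv$ crosses one of the sparse cuts used by the procedure.
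A vertex belongs to the smaller side $S$ of at most $\log_2 n$ of these cuts, so at most $L^{47} n \log_2 n$ edges cross them.
Otherwise $I$ was dropped, after it received $u$, at a call whose set $C$ contains $v$.
The calls at which a given class is dropped have pairwise disjoint sets $C$.
So there are at most $n/L^3$ such vertices $v$ for each class $I$.
In total, the number of irregular pairs is at most
\[
(1 + \log_2 n)\, n^2/L^3 \le n^2/(2L^2).
\]
Hence at most $n/L$ classes lie in $n/L$ or more irregular pairs, and we give each of these its own color.
The other classes can be colored greedily, in order of creation, with at most $k + n/L$ colors.
\proofsquare

Let $\mathcal{Z}$ be the family of all unions of at most $L^{41}$ sets of the form $N(x) \cap N(y)$ with $x \ne y$, including the empty union.
Then $|\mathcal{Z}| \le n^{2L^{41}}$, and so $(n+1)|\mathcal{Z}| \le \exp(L^{42})$.
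Number the rounds in the order they are performed, and let $C^\tau$, $X^\tau$, and $\Lambda^\tau$ be the sets in round $\tau$.
Put $\beta_\tau := 1$ if the round creates a class, and $\beta_\tau := 0$ otherwise.
For any weight function $w$, define
\[
g_\tau(w) := \cost_w(\Lambda^\tau) - w(X^\tau) + \beta_\tau \frac{w(C^\tau)}{|C^\tau|}.
\]
This is linear in $w$, and it is at most zero for the weight function used in round $\tau$.
We identify a set $Z$ with its indicator function, and write $g_\tau(Z)$ and $\cost_Z$ accordingly.
Since $|\Lambda^\tau| + \beta_\tau = |X^\tau| \le L$, we have $|g_\tau(Z)| \le L$.
\medskip

\step{\label{st:Weights} The weight functions can be chosen so that $\sum_{\tau = a}^{b} g_\tau(Z) \le n/L$ for every $Z \in \mathcal{Z}$ and every interval $[a,b]$ of rounds.}

Put $\eta := L^{-5}$.
For $Z \in \mathcal{Z}$ and $1 \le a \le \tau$, let
\[
\mu_\tau(Z,a) := \exp\Big(\eta \sum_{j=a}^{\tau-1} g_j(Z)\Big),
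\]
and let $\Phi_\tau$ be the sum of these numbers.
They are known before round $\tau$.
In that round we use the function $w_\tau$ for which $w_\tau(v)$ is the sum of $\mu_\tau(Z,a)$ over all $(Z,a)$ with $v \in Z$.
Since $e^x \le 1 + x + x^2$ for $|x| \le 1$,
\[
\Phi_{\tau+1} \le (1 + \eta^2L^2)\Phi_\tau + \eta\, g_\tau(w_\tau) + |\mathcal{Z}| \le (1 + L^{-8})\Phi_\tau + |\mathcal{Z}|.
\]
As $\Phi_1 = |\mathcal{Z}|$ and $b \le n$, we get
\[
\mu_{b+1}(Z,a) \le \Phi_{b+1} \le (n+1)|\mathcal{Z}| \exp(nL^{-8}) \le \exp(2L^{42}).
\]
Thus the sum in question is at most $2L^{47} \le n/L$.
\proofsquare

Consider the moment just after a round that creates a class and passes on a family of size $k$.
Let $I_1, \dots, I_k$ be the members of this family at that moment, in order of creation, and let $\Lambda_i$ be the tree of links on $I_i$.
Let $C_i$ be the set $C$ of the call that created $I_i$.
Then $C_1 \supsetneq \dots \supsetneq C_k$, so $|C_i| \le n - i + 1$.
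Put
\[
f(k) := n - \sqrt{n(n-k)}.
\]
We will find an odd complete minor of order at least $f(k) - 5n/L$.
At least $2k - n$ of the sets $I_i$ are single vertices, and these form a clique.
If $k \ge 3n/4$, then $2k - n \ge f(k)$, and this clique suffices.
So we assume $k < 3n/4$ in steps \stepref{st:Load}--\stepref{st:Hall}.

For $i \in \{1, \dots, k\}$ and $Z \in \mathcal{Z}$, put
\[
p_i := \frac12 \sqrt{\frac{n}{n-i+1}}, \qquad \ell_i(Z) := |I_i \cap Z| + \cost_Z(\Lambda_i).
\]
Then $1/2 = p_1 < \dots < p_k < 1$ and $0 \le \ell_i(Z) \le 2L$.
\medskip

\step{\label{st:Load} $\sum_{i=1}^k p_i \ell_i(Z) \le |Z| + n/L$ for every $Z \in \mathcal{Z}$.}

Fix $j$, and consider all rounds from the creation of $I_j$ through the creation of $I_k$.
They are performed by the call that created $I_j$ and by its descendants, so their sets $X^\tau$ are disjoint subsets of $C_j$.
They produce all the vertices and links of $I_j, \dots, I_k$, and they include the rounds that create these classes.
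Summing over these rounds and using~\stepref{st:Weights}, we get
\[
\sum_{i \ge j} \ell_i(Z) \le \sum_\tau \big(|X^\tau \cap Z| + \cost_Z(\Lambda^\tau)\big) \le 2|C_j \cap Z| - \sum_{i \ge j} \frac{|C_i \cap Z|}{|C_i|} + \frac nL.
\]
Multiply by $p_j - p_{j-1}$, where $p_0 := 0$, and sum over $j$.
For $v \in C_1$, let $j(v)$ be the largest $j$ with $v \in C_j$.
We obtain
\[
\sum_{i=1}^k p_i \ell_i(Z) \le \sum_{v \in Z \cap C_1} \Big( 2p_{j(v)} - \sum_{i \le j(v)} \frac{p_i}{|C_i|} \Big) + \frac nL.
\]
For $i \ge 2$ and $m := n-i+1$, we have $2(p_i - p_{i-1}) = 2p_i(1 - (1+1/m)^{-1/2}) \le p_i/m \le p_i/|C_i|$.
Since $2p_1 = 1$, each vertex $v$ contributes at most $1$ to the right side.
\proofsquare

\step{\label{st:Sample} There is $J \subseteq \{1, \dots, k\}$ such that $|J| \ge f(k) - 2n/L$ and $\sum_{i \in J} \ell_i(Z) \le |Z| + 2n/L$ for every $Z \in \mathcal{Z}$.}

Put each $i$ in $J$ independently with probability $p_i$.
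The expected size of $J$ is
\[
\frac{\sqrt n}{2} \sum_{m = n-k+1}^{n} \frac{1}{\sqrt m} \ge n - \sqrt{n(n-k+1)} \ge f(k) - 1,
\]
where the last inequality uses $n - k \ge n/4$.
By Hoeffding's inequality~\cite{Hoeffding}, a sum of at most $n$ independent variables with values in $[0,2L]$ differs from its mean by more than $n/L$ with probability at most $2\exp(-L^{46}/2)$.
We apply this to $|J|$ and to the $|\mathcal{Z}| \le \exp(L^{42})$ sums in the statement.
With positive probability none of them deviates that much, and the assertion follows from~\stepref{st:Load}.
\proofsquare

\step{\label{st:Hall} $G$ has an odd complete minor of order at least $f(k) - 5n/L$.}

Put $U := \bigcup_{i \in J} I_i$ and $\Lambda^* := \bigcup_{i \in J} \Lambda_i$, so that $|\Lambda^*| \le n$.
For a link $\lambda$, let $\Gamma(\lambda)$ be the set of all common neighbors of its ends.
Let $M \subseteq \Lambda^*$.
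Starting with $Z = \emptyset$, add $\Gamma(\lambda)$ to $Z$ as long as some $\lambda \in M$ has $|\Gamma(\lambda) \setminus Z| \ge L^9$.
This happens at most $L^{41}$ times, so the final set $Z$ belongs to $\mathcal{Z}$.
Every $\lambda \in M$ now has cost at least $1 - L^9/D \ge 1 - 1/L$ with respect to $Z$.
By~\stepref{st:Sample},
\[
|U \cap Z| + (1 - 1/L)|M| \le |Z| + 2n/L.
\]
Hence the sets $\Gamma(\lambda) \setminus U$ with $\lambda \in M$ cover at least $|Z \setminus U| \ge |M| - 3n/L$ vertices.
By the deficiency form of Hall's theorem, all but at most $3n/L$ links $\lambda \in \Lambda^*$ can be assigned distinct vertices $u_\lambda \in \Gamma(\lambda) \setminus U$.

Discard each $i \in J$ for which some link of $\Lambda_i$ has no assigned vertex.
For the remaining $i$, replace each link $\lambda \in \Lambda_i$ by the path of length two through $u_\lambda$.
This gives at least $f(k) - 5n/L$ disjoint trees in $G$.
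Color the vertices of $U$ red and the vertices $u_\lambda$ blue.
Each tree is properly colored, and every two trees are joined by a red edge because the sets $I_i$ are pairwise adjacent.
\proofsquare

Since $G$ has no odd $K_t$ minor, we have $f(k) \le t + 5n/L$ in all cases.
The function $x \mapsto 2x - x^2/n$ is the inverse of $f$ on $[0,n]$, and its derivative lies between $0$ and $2$ there.
Hence $k \le 2t - t^2/n + 10n/L$.
Counting the colors in~\stepref{st:Color} and those used at the start, the original graph has chromatic number at most $2t - t^2/n + 13n^{49/50}$.
\proofsquare

\section{Proof of Theorem~\ref{thm:Small}}\label{sec:Small}

Put $q := 2t-7$, and let $G$ be a counterexample with as few vertices as possible.
By Theorem~\ref{thm:Extremal}, some vertex $v$ has degree $d \le 2t - 5 = q+2$.
Put $H := G[N(v)]$, and let $I$ be a maximum independent set of $H$.
In every $q$-coloring of $G - v$, all $q$ colors appear on $H$.
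In particular $d \ge q \ge t$, so $H$ is not complete and $|I| \ge 2$.

Contract $I \cup \{v\}$ to one vertex and color the resulting minor with $q$ colors.
This gives a $q$-coloring of $G - v$ in which $I$ is monochromatic and the other $q-1$ colors are exactly those on $H - I$.
Let $R$ be the set of vertices of $H$ whose color appears only once on $H$.
\medskip

\step{\label{st:Good} $(H,R)$ is $s$-good for some $s$ with $s + |R| = 2t-2$.}

We have $q - 1 \le d - |I| \le q$.
If $d - |I| = q-1$, then $|R| = 2t - 8 \ge 8$ and $|I| \in \{2,3\}$.
Apply Lemma~\ref{lem:Alpha2} to the subgraph induced by $I$ and six roots, or Lemma~\ref{lem:Alpha3} to the subgraph induced by $I$ and eight roots.
In either case $(H,R)$ is $6$-good.
If $d - |I| = q$, then $|I| = 2$, and exactly two vertices of $H - I$ share a color.
So $|R| = 2t-9 \ge 7$, and $H - R$ consists of two disjoint pairs of nonadjacent vertices.
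Lemma~\ref{lem:Alpha2}, applied to these four vertices and seven roots, shows that $(H,R)$ is $7$-good.
\proofsquare

\step{\label{st:Chains} Any two vertices of $R$ are joined by a path of $G - v$ that uses only their two colors.}

Otherwise we exchange the two colors on the two-colored component containing one of the vertices.
Its old color then disappears from $H$, a contradiction.
\proofsquare

Take the two bunches given by~\stepref{st:Good}.
The number $|R| - s$ of roots outside them is even, so we can split these roots into pairs.
Let $A$ consist of the roots of the first bunch and one root from each pair, and put $B := R \setminus A$.
By~\stepref{st:Chains}, Lemma~\ref{lem:Kempe} applies to $A$ and $B$ in $G - v$.
The resulting sets $W_r$ avoid $V(H) \setminus R$, since the vertices there have other colors.
Contract each $W_r$ onto $r$.
Now $A$ is complete to $B$, and all edges of $H$ are still present.
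The $s$ pieces and the $(|R|-s)/2$ pairs are thus $t-1$ disjoint connected sets that are pairwise adjacent.
All of them are adjacent to $v$.
So $G$ has a $K_t$ minor, a contradiction.
\proofsquare

Apart from Theorem~\ref{thm:Extremal}, this proof uses only that $t \ge 8$.

\section{Proof of Theorem~\ref{thm:Half}}\label{sec:Half}

Consider sequences of pairs $(X_1,Y_1), \dots, (X_m,Y_m)$ in which the \emph{classes} $X_i$ are disjoint nonempty independent sets with union $U$, the sets $Y_i \subseteq U \setminus X_i$ are pairwise disjoint, and the following hold.
\begin{itemize}
\item[(i)] The edges between $X_i$ and $Y_i$ form a connected graph on $X_i \cup Y_i$.
\item[(ii)] The classes adjacent to any one component of $G - U$ are pairwise adjacent.
\item[(iii)] For each $j$, the classes $X_i$ with $i < j$ that are adjacent to $X_j$ are pairwise adjacent.
\end{itemize}
The empty sequence qualifies.
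Choose such a sequence with $U$ maximal.
\medskip

\step{\label{st:Cover} $U = V(G)$.}

Suppose $C$ is a component of $G - U$, and let $\mathcal{A}$ be the family of classes adjacent to $C$.
Apply Lemma~\ref{lem:Parity} to $C$ and the sets $N(X_i) \cap V(C)$ with $X_i \in \mathcal{A}$.
We treat each nonempty side $S$ of the resulting subgraph as follows, writing $S'$ for the other side.
If $S$ meets all of these sets, we append the pair $(S,S')$ to the sequence.
Otherwise some $X_i \in \mathcal{A}$ is adjacent to $S'$ but not to $S$, and we replace $(X_i,Y_i)$ by $(X_i \cup S, Y_i \cup S')$.
Both choices are made with reference to the original classes.

The two sides go to different classes, so the requirements on disjointness and independence still hold, as does (i).
The members of $\mathcal{A}$ and the new classes are pairwise adjacent.
No other class has a neighbor in $C$, and no two old classes become adjacent for the first time.
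Thus (ii) and (iii) also hold, contrary to the maximality of $U$.
\proofsquare

Color the classes greedily in the order $X_1, \dots, X_m$.
By~\stepref{st:Cover} this colors $G$, so some class is adjacent to at least $t-1$ earlier classes.
By (iii) we obtain $t$ pairwise adjacent classes, and spanning trees of the graphs in (i) are the required trees.
Finally, suppose each vertex is replaced by a red twin and a blue twin.
Using the red copies of each $X_i$ and the blue copies of each $Y_i$ makes the trees disjoint and gives an odd $K_t$ minor.
\proofsquare

\end{document}
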